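\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cc}{\mathfrak c}
\newcommand{\MT}{\mathsf M}
\newcommand{\MQ}{\mathsf Q}
\newcommand{\BTop}{B\widetilde{\mathrm{Top}}_h}
\newcommand{\BDiff}{B\mathrm{Diff}_h}
\newcommand{\BSPL}{B\mathrm{SPL}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Aspherical manifolds with nontrivial center]{Tautological classes and bordism of\\ aspherical manifolds with nontrivial center}
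\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hebestreit, Land, L\"uck and Randal-Williams conjectured that the tautological classes of a closed aspherical manifold with nontrivial center vanish with any coefficients. Bustamante found counterexamples mod $2$. We give counterexamples at every prime, and we represent every torsion oriented bordism class by such a manifold. In the other direction, we prove the central part of Burghelea's conjecture for every group with a finite classifying space, and show that the center of such a group is finitely generated. It follows that, for manifolds satisfying the block Borel conjecture, the vanishing conjecture holds exactly for the torsion-free coefficient rings. Its unrestricted rational form is equivalent to the Novikov conjecture for groups with a finite classifying space.
\end{abstract}
\maketitle

\section{Introduction}
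Call a manifold $M$ \emph{centered} if it is closed, connected and aspherical, and the center $\mathrm Z(\pi_1M)$ is nontrivial. By a theorem of Gottlieb \cite{gottlieb}, its Euler characteristic is then zero. Hebestreit, Land, L\"uck and Randal-Williams \cite{HLLRW} proposed a far-reaching generalization. Let $M$ be oriented of dimension $n$, let $R$ be a commutative ring, and let $\BTop(M)$ classify topological $M$-block bundles with homotopically trivial fiber transport. Evaluating $\cc\in H^*(B\mathrm{STop}\times K(\Z,n);R)$ on the stable vertical tangent bundle and the fiberwise Euler class, and integrating over the fiber, gives a \emph{tautological class}
\[
\kappa_\cc\in H^{*-n}(\BTop(M);R).
\]
On fiber bundles these are the usual tautological classes. The \emph{vanishing conjecture} of \cite{HLLRW} says that they are all zero when $M$ is centered.

The conjecture is proved in \cite{HLLRW} for $R=\Q$ under two hypotheses. The first is the \emph{identity block Borel conjecture}, which says that the natural map $\BTop(M)\to K(\mathrm Z(\pi_1M),2)$ is a weak equivalence. For $n\geq5$ it follows from the Farrell--Jones conjectures. The second is the \emph{central part of Burghelea's conjecture}, which says that $H^*(\pi_1M/\langle z\rangle;\Q)$ vanishes in high degrees for each central $z$. For $R=\Z$ they also assume that the center is finitely generated, and note that it is open whether this always holds.

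Bustamante \cite{B} disproved the conjecture for $R=\F_2$. He found smooth oriented centered manifolds with non-nilpotent tautological classes in the dimensions $4j+1\geq5$, and non-bounding ones in the dimensions $5a+4b$ with $a\geq1$, $b\geq0$. Our first two theorems extend these results. We write $\mathrm{Diff}_h(M)$ for the group of diffeomorphisms homotopic to the identity.

\begin{theoremalpha}\label{A}
The vanishing conjecture is false over $\F_p$ for every prime $p$. More precisely:
\begin{enumerate}
\item For $n=5$, $n=7$ and every $n\geq9$, there is a smooth oriented centered $n$-manifold $M$ such that $H^*(\BDiff(M);\F_2)$ contains non-nilpotent tautological classes in infinitely many degrees.
\item For every odd prime $p$, there is an oriented centered PL manifold $M$ such that $H^*(\BTop(M);\F_p)$ contains a non-nilpotent tautological class of positive degree.
\end{enumerate}
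\end{theoremalpha}

A group is of \emph{type F} if it has a finite classifying complex.

\begin{theoremalpha}\label{B}
Let $n\geq1$. A class in $\mathfrak N_n$ contains a smooth centered manifold if and only if its Euler characteristic is even. Every torsion class in $\Omega^{\mathrm{SO}}_n$ contains a smooth centered manifold. If the Novikov conjecture holds for groups of type F, then no other class in $\Omega^{\mathrm{SO}}_n$ does.
\end{theoremalpha}

The next theorem removes two of the three hypotheses of \cite{HLLRW}.

\begin{theoremalpha}\label{C}
Let $\Gamma$ have a finite classifying complex of dimension $n$. Then $\mathrm Z(\Gamma)$ is finitely generated, and $\cd_\Q(\Gamma/A)\leq n-\rank A$ for every subgroup $A\subset\mathrm Z(\Gamma)$. In particular, every closed aspherical manifold has finitely generated center and satisfies the central part of Burghelea's conjecture.
\end{theoremalpha}

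This lets us say how much of the vanishing conjecture survives.

\begin{theoremalpha}\label{D}\leavevmode
\begin{enumerate}
\item The vanishing conjecture over $R$ holds for all oriented centered manifolds satisfying the identity block Borel conjecture if and only if the additive group of $R$ is torsion-free.
\item The vanishing conjecture over $\Q$ holds for all oriented centered manifolds if and only if the Novikov conjecture holds for all groups of type F.
\end{enumerate}
\end{theoremalpha}

Our examples come from Bustamante's construction: hyperbolize a periodic map and take its mapping torus. At odd primes the periodic map is built from PL bundles whose Wu classes have nonzero Bocksteins.

For Theorem \ref{C}, we observe that the trivial module of $\Gamma/\langle z\rangle$ has an eventually periodic resolution. Hence all its rational homology is carried by bar simplices whose entries lie in one finite set, and such cycles bound in high degrees. To our knowledge, the principle that sparse cycles of high degree bound originates in OpenAI's proof of the Bass trace conjecture \cite{OAI}, and we claim no priority for it. We prove the version we need in full. The proof uses the minimal separating sets of Papasoglu \cite{papa} and Nabutovsky \cite{nab}, made equivariant with an invariant measure as in the work of Braun--Sauer \cite{BS} and Alpert \cite{alpert}.

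\section{Hyperbolization and mapping tori}\label{sec:hyp}
In Sections \ref{sec:hyp}--\ref{sec:odd}, $p$ is a prime and (co)homology has coefficients in $\F_p$. Actions on oriented manifolds preserve the orientation. For a closed oriented $C_p$-manifold $X$ and a stable characteristic class $\cc$, put
\[
\kappa_\cc(X)=\int_X\cc(TX)\in H^*(BC_p),
\]
where $\int_X$ is fiber integration in the Borel construction. For any $C_p$-manifold $X$, let $\MT(X)=S^1\times_{C_p}X$. This is the mapping torus of a generator, and $S^1$ acts on it.

We use the following properties of the Davis--Januszkiewicz hyperbolization \cite[Sections 1 and 4c]{DJ}. It assigns to a closed connected PL manifold $X$ with a triangulation a closed connected nonpositively curved PL manifold $W$, naturally for simplicial automorphisms. Hyperbolizing the cone on $X$ and deleting a neighborhood of the cone point gives an equally natural bordism from $X$ to such a $W$, which is oriented if $X$ is \cite[Section 1g]{DJ}. If a finite group acts smoothly on $X$, one uses an equivariant smooth triangulation \cite{illman}. Then the group acts smoothly on $W$, and there is an equivariant map $W\to X$ of degree one (mod $2$ in the unoriented case), covered by an equivariant stable isomorphism of tangent bundles \cite[Section 2]{B}.

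\begin{lemma}\label{lem:hyp}
Let $X$ be a closed $C_p$-manifold of dimension $d\geq2$ which is either smooth, or oriented and PL. There is a centered $(d+1)$-manifold $M$ in the same category, oriented if $X$ is, with a circle action and a $\mathrm{CAT}(0)$ fundamental group, such that:
\begin{enumerate}
\item if $X$ is smooth, then $M$ is bordant to $\MT(X)$, in the oriented sense if $X$ is oriented;
\item if $X$ is oriented and $0\neq\kappa_\cc(X)\in H^{2j+1}(BC_p)$, then the class $\kappa_\cc$ of $M$ pulls back to a nonzero element of $H^{2j}(BS^1)$. In particular it is not nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
Components with trivial action contribute neither to the bordism class of $\MT(X)$ nor to odd-degree classes $\kappa_\cc(X)$. We discard them, and take $X=S^d$ if nothing remains. Equivariant $0$-surgeries on free orbits then make $X$ connected.

Let $W$ be the hyperbolization of $X$ and put $M=\MT(W)$. This manifold is locally isometric to $\R\times W$, so it is nonpositively curved. An orbit of the circle action represents a central element of $\pi_1M$, which is nontrivial because it has degree $p$ over $S^1/C_p$.

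In the smooth case $M\to\MT(X)$ is stably tangential of degree one. It therefore preserves characteristic numbers, which gives (1).

For (2), note that $\kappa_\cc(W)=\kappa_\cc(X)$, by the tangential map or by the equivariant bordism. The Borel constructions $M/\!/S^1$ and $W/\!/C_p$ coincide, and their vertical tangent bundles agree stably. So the pullback of $\kappa_\cc$ is the image of $\kappa_\cc(X)$ under the Gysin map $H^{2j+1}(BC_p)\to H^{2j}(BS^1)$, which is an isomorphism.
\end{proof}

\section{Mapping tori of involutions}
Here $p=2$, all manifolds are smooth, and $H^*(BC_2)=\F_2[t]$. We denote by $s_m$ the $m$th power sum of the Stiefel--Whitney roots, by $\lambda\to\R P^b$ the tautological line bundle, and by $\epsilon$ a trivial line bundle. Put $y=w_1(\lambda)$.

\begin{lemma}\label{lem:Xd}
For each even $d\geq4$ there is a closed oriented $C_2$-manifold $X_d$ of dimension $d$ such that, for all odd $m>d$,
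\[
\kappa_{s_m}(X_d)=\left(1+\binom{m-1}{d-2}\right)t^{m-d}.
\]
\end{lemma}
\begin{proof}
Put $b=d-2$. The disc bundle $D(\lambda\oplus\epsilon)$ over $\R P^b$ is an orientable manifold, and fiberwise multiplication by $-1$ preserves its orientation. Its boundary is the double of $D(\lambda)$, and $D(\lambda)$ is a punctured $\R P^{d-1}$. Equivariantly, the boundary is thus the antipodal sphere $S^{d-1}$ with a copy of $\R P^{d-1}$ summed in at each pole. Since $\R P^{d-1}$ bounds an oriented manifold $N$, we can glue on the boundary connected sum of $D^d$ with two interchanged copies of $N$. This defines $X_d$. Its fixed set consists of $\R P^b$ and a point.

We apply the localization formula \cite[Section 5.3]{AP}. At the isolated point, $s_m$ restricts to $dt^m=0$. On $\R P^b$ it restricts to $t^m+(t+y)^m$, and the normal Euler class is $t(t+y)$. Hence $\kappa_{s_m}(X_d)$ is the coefficient of $y^b$ in $t^{m-1}/(t+y)+(t+y)^{m-1}/t$.
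\end{proof}

The next lemma belongs to the classical study of bordism classes fibered over the circle \cite{CF,burdick}. We include a proof, using projective bundles of the kind considered by Stong \cite{stong}.

\begin{lemma}\label{lem:ideal}
The classes of the manifolds $\MT(X)$, for closed oriented $C_2$-manifolds $X$, form the torsion subgroup of $\Omega_*^{\mathrm{SO}}$. Without orientations, they form the kernel of the Euler characteristic $\mathfrak N_*\to\F_2$.
\end{lemma}
\begin{proof}
These classes form ideals $J\subset\Omega^{\mathrm{SO}}_*$ and $J'\subset\mathfrak N_*$. They lie in the stated subgroups because $\MT(X)$ is doubly covered by $S^1\times X$.

We first find elements which are indecomposable in $\mathfrak N_*$, that is, $n$-manifolds whose number $s_n$ is nonzero. If $L_1,\dots,L_l$ are line bundles over $B$, with $l\geq2$ and $x_i=w_1(L_i)$, then the projective bundle of their sum has
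\[
s_n=\Big\langle\sum_i(1+x_i)^n\prod_j(1+x_j)^{-1},[B]\Big\rangle,\qquad n=\dim B+l-1 .
\]
Let $\mu_1,\mu_2$ be the M\"obius bundles on the two factors of $T^2$. Suppose that $n\geq9$ is odd and not of the form $2^j-1$. By Lucas' theorem there is an even $b\leq(n-1)/2\leq n-5$ with $\binom{n-1}b$ even. The total space of
\[
\mathbb P(\mu_1\oplus\mu_2\oplus(\mu_1\otimes\mu_2)\oplus\lambda\oplus\epsilon^{n-b-5})\longrightarrow T^2\times\R P^b
\]
is orientable, since the vector bundle has even rank and the same $w_1$ as the base. It is the mapping torus of an involution over the first circle, and the formula gives $s_n=1+\binom{n-1}b=1$. For $n=5$ we use $\MT(X_4)$, which has $s_5=1$ since $\kappa_{s_5}(X_4)=t$. For even $n\geq4$, the mapping torus $\mathbb P(\mu_1\oplus\mu_2\oplus\epsilon^{n-3})\to T^2$ has $s_n=1$.

By Thom's theorem, the ring $\mathfrak N_*/J'$ is therefore generated by $\R P^2$. The powers of $\R P^2$ have odd Euler characteristic, which proves the unoriented statement.

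For the oriented statement we use Wall's results \cite{wall}. For each odd $n\neq2^j-1$ he gives an oriented Dold manifold $P_n$ with an orientation reversing involution. The torsion ideal of $\Omega^{\mathrm{SO}}_*$ has exponent $2$ and is generated by the hypersurfaces
\[
\{\theta_1\cdots\theta_r=1\}\subset\MT(P_{n_1})\times\dots\times\MT(P_{n_r}),\qquad r\geq1,
\]
where $\theta_i$ is the projection of the $i$th factor to $S^1/C_2$. For $r=1$ the hypersurface is $P_{n_1}$, and for $r\geq2$ it is decomposable in $\mathfrak N_*$.

If $r\geq2$, the circle acts on the hypersurface by $(z,z^{-1},1,\dots,1)$, and $\theta_1$ is equivariant. So the hypersurface lies in $J$. Assume inductively that $J$ contains all torsion in degrees below $n$. Then the torsion in degree $n$ is spanned by decomposable elements of $J$, together with $P_n$ when $n$ is odd and not of the form $2^j-1$. In that case $J$ also contains an indecomposable element of degree $n$, so it contains $P_n$.
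\end{proof}

\section{Periodic maps of odd prime order}\label{sec:odd}
Let $p$ be odd and write $H^*(BC_p)=\Lambda[u]\otimes\F_p[t]$ with $\beta u=t$. The Wu classes of an oriented bundle with Thom class $U$ are defined by $P^jU=q_jU$. Let $N_j$ be the $j$th Newton polynomial in the $q_i$, which is additive under Whitney sum. We write $\MQ_k$ for the Milnor primitives, and $\doteq$ for equality up to a nonzero scalar. Recall that $H^*(B\mathrm{STop})=H^*(\BSPL)$, since $p$ is odd. The aim of this section is the following.

\begin{proposition}\label{prop:odd}
There are a closed oriented PL $C_p$-manifold $X$ and a class $\cc\in H^*(\BSPL)$ such that $\kappa_\cc(X)$ is nonzero and has odd degree at least $3$.
\end{proposition}

\subsection{A PL bundle}
Let $V=C_p\times C_p$, and let $\chi$ run through $p+1$ surjections $V\to C_p$ with distinct kernels. For $j\geq1$ and $k\geq0$ put
\[
\gamma_j=\sum_\chi\chi^*(ut^{j(p-1)-1}),\qquad \pi_j=\sum_\chi\chi^*(t^{j(p-1)}),\qquad j_k=\frac{p^k-1}{p-1}.
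\]
Then $\MQ_k\gamma_j\doteq\pi_{j+j_k}$ and $\MQ_k\pi_j=0$. Moreover,
\begin{equation}\label{eq:sums}
\gamma_j=0\ \ (j<p),\qquad\pi_j=0\ \ (j\leq p),\qquad\pi_{ip+1}\neq0\ \ (i\geq1).
\end{equation}
To see this, write $-\pi_j=\sum_{a,b\in\F_p}(at_1+bt_2)^{j(p-1)}$, and similarly for $\gamma_j$. As a function of $(a,b)$, the power $(at_1+bt_2)^e$ is a polynomial whose degree is at most the sum of the base $p$ digits of $e$. In the first two cases of \eqref{eq:sums} we are therefore summing a polynomial of degree at most $p-1<2(p-1)$ over $\F_p^2$, which gives zero. In the third case, with $j=ip+1$, the coefficient of $t_1^{p-1}t_2^{(j-1)(p-1)}$ in $-\pi_j$ is $\binom{j(p-1)}{p-1}=1$.

\begin{lemma}\label{lem:bundle}
Let $B$ be a finite skeleton of $BV$ and let $\sigma$ generate $H^1(S^1)$. There is a stable oriented PL bundle $\xi$ over $S^1\times B$ with $q_j(\xi)\doteq\sigma\gamma_j$ and $\MQ_kU\doteq\sigma\pi_{j_k}U$ for all $j,k\geq1$.
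\end{lemma}
\begin{proof}
Let $\tau:\Sigma^\infty BC_p\to S^0$ be the reduced transfer, that is, the stable cohomotopy class of the virtual $C_p$-set $[C_p]-p$. The virtual $V$-set $\sum_\chi[V/\ker\chi]-[V]-p$ defines the class
\[
\theta=\sum_\chi\chi^*\tau-\tau_1\tau_2-p\tau_1-p\tau_2:\Sigma^\infty B\to S^0,
\]
where $\tau_1,\tau_2$ come from the two factors of $V$. The permutation representation of this virtual set is zero, so $\theta$ vanishes in $KO$-theory.

The stable spherical fibration over $\Sigma B$ with clutching map $1+\theta$ has the cone of $\theta$ as its Thom spectrum. It is therefore $KO$-orientable. By Sullivan's theorem, $KO$-orientability is the only obstruction to a PL structure after inverting $2$; see \cite[Chapter 5]{MM}. Thus a multiple of this fibration by a power of $2$ is a PL bundle. Let $\xi$ be its pullback to $S^1\times B$.

The Steenrod operations on the bottom class of the cone depend additively on $\theta$. They vanish for a composite of two maps that are zero in cohomology, so the last three terms of $\theta$ do not contribute. The cone of the transfer is a suspended stunted lens spectrum, on whose bottom class the operations act as on $ut^{-1}$ (compare \cite{KP}). The lemma follows from $P^j(ut^{-1})\doteq ut^{j(p-1)-1}$ and $\MQ_k(ut^{-1})\doteq t^{p^k-1}$.
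\end{proof}

\subsection{A PL characteristic number}
\begin{lemma}\label{lem:number}
Let $Z$ be a finite complex of dimension $D=2p^2-1$, and let $0\neq y\in H^D(Z)$. There are a closed oriented PL manifold $F$, a map $f:F\to Z$ and a class $\cc\in H^*(\BSPL)$ with $\langle\cc(TF)f^*y,[F]\rangle\neq0$.
\end{lemma}
\begin{proof}
Let $E=M\mathrm{SPL}_{(p)}$ and $\Phi=\MQ_3\MQ_2\MQ_1\MQ_0$. We first show that $\Phi$ is nonzero on $H^d(E)$ for $d=2(p-1)(5p+1)$. Take $B$ large in Lemma \ref{lem:bundle} and consider $\xi^{\times4}$ over $(S^1\times B)^4$. For $\phi\in H^*(B)$, let $[\phi]$ be the sum of the four pullbacks of $\sigma\phi$. By \eqref{eq:sums} and $\sigma^2=0$, this bundle has
\[
q_p^2N_{3p+1}U\doteq[\gamma_p]^2[\gamma_{3p+1}]U,\qquad\MQ_0U=\MQ_1U=0 .
\]
Apply the derivations $\MQ_0,\MQ_1,\MQ_2,\MQ_3$ in turn. Since $\pi_p=0$ and $[\pi_{p+1}]^2=0$, we obtain, up to nonzero scalars,
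\begin{gather*}
[\gamma_p]^2[\pi_{3p+1}]U,\qquad[\gamma_p][\pi_{p+1}][\pi_{3p+1}]U,\qquad[\pi_{2p+1}][\pi_{p+1}][\pi_{3p+1}]U,\\
[\pi_{p^2+p+1}][\pi_{2p+1}][\pi_{p+1}][\pi_{3p+1}]U .
\end{gather*}
The four classes $\pi_j$ in the last product are nonzero and have distinct degrees, so the product is nonzero by the K\"unneth theorem.

Dually, there is $x\in H_*(E)$ with $0\neq\Phi x\in H_d(E)$. Choose $w\in H_D(Z)$ with $\langle y,w\rangle=1$. The slant product of $\Phi(x\otimes w)\in H_{d+D}(E\wedge Z_+)$ with $y$ is $\pm\Phi x\neq0$.

Up to a unit, $\Phi$ is the composite of the connecting maps $BP\langle k-1\rangle\to\Sigma^{2p^k-1}BP\langle k\rangle$ for $0\leq k\leq3$, followed by $BP\langle3\rangle\to BP\langle-1\rangle=H\F_p$ \cite{wilson}. So $\Phi(x\otimes w)$ lifts to $BP\langle3\rangle$-homology. As $d+D<2p^4-2$, it lifts further to $\pi_{d+D}(BP\wedge E\wedge Z_+)$. The Hurewicz image of this lift has nonzero slant product with $y$.

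The ring spectrum $E$ is complex oriented, so $BP\wedge E$ is a wedge of suspensions of $E$. Hence some element of $\pi_*(E\wedge Z_+)$ also has a Hurewicz image whose slant product with $y$ is nonzero. The PL Pontryagin--Thom theorem \cite{williamson} finishes the proof.
\end{proof}

\subsection{The action}
Let $Y$ be a compact oriented PL $C_p$-manifold with free action on $\partial Y$. By the localization theorem \cite[Section 3.1]{AP}, the groups $H^*_{C_p}(Y,\partial Y)$, $H^*_{C_p}(Y)$ and $H^*_{C_p}(Y^{C_p})$ agree after inverting $t$. Thus $\kappa_\cc(Y)\in t^{-1}H^*(BC_p)$ is defined, and it depends only on a neighborhood of the fixed set.

\begin{lemma}\label{lem:Y}
There are such a $Y$ and a class $\cc$ for which $\kappa_\cc(Y)$ is nonzero and has odd degree.
\end{lemma}
\begin{proof}
Let $Z$ be the $D$-skeleton of $S^1\times B$, with $B$ large. The class $y=\beta q_{p+1}(\xi)\doteq\sigma\pi_{p+1}$ is nonzero in $H^D(Z)$. Let $F,f,\cc$ be given by Lemma \ref{lem:number}, so that $\dim F=|\cc|+D$.

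Represent $\xi$ and an inverse $\eta$ by PL Euclidean bundles of even rank over $Z$, with $\eta\oplus\xi\cong\epsilon^k$. Let $C_p$ act on $\zeta=\eta^{\oplus p}\oplus\xi$ by permuting the copies of $\eta$. The total space of $f^*\zeta$ is an oriented PL $C_p$-manifold with fixed set $F\times\R^k$. Let $N$ be an invariant regular neighborhood of the zero section. Extend the projection $N^{C_p}\to\R^k$ to an invariant PL map $h:N\to\R^k$. For generic $v$ near $0$, the preimage $Y=h^{-1}(v)$ is a compact oriented PL manifold with an equivariant product neighborhood $Y\times\R^k$. Its fixed set $F\times\{v\}$ lies in its interior. On Borel constructions, its stable tangent bundle is the pullback of $TF\oplus f^*\zeta$.

Let $\mathcal P$ denote Steenrod's total power: the equivariant external $p$th power, restricted to the diagonal. Define $e(\eta)\in H^*(Z\times BC_p)$ by $\mathcal P(U_\eta)=e(\eta)U_\eta$, and define $e(\xi)$ likewise. Since $\mathcal P$ is multiplicative, $e(\eta)e(\xi)\doteq t^{k(p-1)/2}$. On $N^{C_p}$, the dual class of $Y$ restricts to $U_\eta U_\xi$, while the dual class $U_\zeta$ of the zero section restricts to $e(\eta)U_\eta U_\xi$. By localization, the former dual class is $e(\eta)^{-1}$ times the latter. Therefore
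\[
\kappa_\cc(Y)\doteq t^{-k(p-1)/2}\int_F\cc(TF\oplus f^*\zeta)\,f^*e(\xi).
\]
Expand $\cc(TF\oplus f^*\zeta)=\cc(TF)+\sum\cc'(TF)f^*\cc''(\zeta)$, where $|\cc'|<|\cc|$. As $\dim Z=D$, only the first term contributes, and it pairs with the component of $e(\xi)$ in $H^D(Z)\otimes H^*(BC_p)$. By Steenrod's definition of the reduced powers, $e(\xi)$ is a sum of terms $q_i(\xi)t^{a}$ and $\beta q_i(\xi)ut^{a-1}$ with nonzero coefficients, where $a=(p-1)(\frac12\rank\xi-i)$. Since $D=|\beta q_{p+1}|$, we get
\[
\kappa_\cc(Y)\doteq\langle\cc(TF)f^*y,[F]\rangle\,ut^j\neq0
\]
for some $j\in\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
It remains to close up $Y$. Let $L$ be the disjoint union of $\C P^2$ with the linear action of weights $(1,0,0)$ and $\overline{\C P^2}$ with the trivial action. On the bordism group $\Omega^{\mathrm{SPL}}_*(BC_p)$ of free actions, multiplication by $L$ is the cap product with the Pontryagin--Thom class of the bundle $L/\!/C_p\to BC_p$. This class vanishes over a point, so its $K$th power vanishes over the $(K-1)$-skeleton. Hence $\partial Y\times L^K$ bounds a free oriented $C_p$-manifold when $K$ is large. Gluing that manifold to $Y\times L^K$ gives a closed manifold $X$.

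Put $\mathcal H=H_*(\BSPL)$, and assemble the classes $\kappa_\cc(Y)$, for all $\cc$, into an element $\kappa(Y)\in\Lambda[u]\otimes\mathcal H((t))$. Its $u$-component is nonzero by Lemma \ref{lem:Y}. The Whitney formula gives
\[
\kappa(X)=\kappa(Y)\kappa(L)^K .
\]
The action on $L$ extends to the circle and $L$ bounds nonequivariantly, so $\kappa(L)\in t\mathcal H[[t]]$. It suffices to show that $\kappa(L)$ is not a zero divisor. Then the $u$-component of $\kappa(X)$ is nonzero, and it is divisible by $t$ for large $K$.

By Tsuchiya \cite[Theorem 2-22]{tsuchiya}, $\mathcal H$ is the tensor product of a polynomial algebra on even generators and an exterior algebra on odd generators. Grading by exterior length, we see that a series is not a zero divisor if it is nonzero modulo the odd generators. The first component of $L$ has stable Chern roots $x,x,x+t$, subject to $x^2(x+t)=0$. With $m=2p-2$ this gives
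\[
\kappa_{N_2}(L)\doteq\int_{\C P^2}\big(2x^m+(x+t)^m\big)=(m+1)t^{m-2}\neq0 .
\]
Since $N_2$ is primitive, one coefficient of $\kappa(L)$ is an indecomposable element of even degree. Such an element is nonzero modulo the odd generators.
\end{proof}

\section{Cycles with bounded steps}
Let $Q$ be a group generated by a finite set $S$ with $1\in S=S^{-1}$, and let $d$ be the left invariant word metric. A simplex $(g_0,\dots,g_m)$ of the homogeneous bar complex is an \emph{$S$-path} if $g_{i-1}^{-1}g_i\in S$ for all $i$. The origin of the following statement and of its method was discussed in the introduction.

\begin{proposition}\label{prop:sparse}
If $m\geq30|S|^8$, then every class in $H_m(Q;\R)$ represented by a linear combination of orbits of $S$-paths is zero.
\end{proposition}

We will cut the union of the $S$-paths $m$ times in succession, each time as cheaply as possible, and show that the $m$ cuts have no common point.

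\subsection{The available cuts}
Let $X$ be the $\Delta$-complex formed by the $m$-dimensional $S$-paths and their faces. It is locally finite, and $Q$ permutes its simplices freely with finitely many orbits. For $x\in Q$, let $f_x:X\to\R$ be the simplexwise affine extension of $d(x,\cdot)$.

On an $m$-simplex with barycentric coordinates $t_i$, use $u_i=t_i+\dots+t_m$, $1\leq i\leq m$, as Euclidean coordinates. The simplex then has volume $1/m!$. Since $\partial f_x/\partial u_i=d(x,g_i)-d(x,g_{i-1})$, we have $|\nabla f_x|\leq\sqrt m$. Let $\vol_k$ denote $k$-dimensional measure, summed over the open $m$-simplices.

The sets $\{f_x\leq m\}$ cover $X$. An $S$-path that meets $\{f_x\leq2m\}$ has $d(x,g_0)\leq3m$, so
\begin{equation}\label{eq:ball}
\vol_m\{f_x\leq2m\}\leq|S|^{4m}/m! .
\end{equation}

For $j=1,\dots,m$ we now choose a finite nonempty set $T_j\subset I_j=(2m-j,2m-j+1)$. Let $H_j$ be the union of the level sets $\{f_x=r\}$ with $x\in Q$ and $r\in T_j$. Let $K_j$ be the decomposition of the open simplices of $X$ into relatively open convex cells cut out by the level sets in $H_1,\dots,H_j$. We require:
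\begin{enumerate}
\item[(a)] no $f_x$ takes a value in $T_j$ at a vertex of $K_{j-1}$;
\item[(b)] for every $x$ and every $(m-j+1)$-cell $P$ of $K_{j-1}$ in an open $m$-simplex,
\[
\frac1{|T_j|}\sum_{r\in T_j}\vol_{m-j}(P\cap\{f_x=r\})\leq2\sqrt m\,\vol_{m-j+1}(P\cap f_x^{-1}(I_j)).
\]
\end{enumerate}
A sufficiently fine generic arithmetic progression in $I_j$ has these properties. Indeed, by invariance we may take $x=1$, and then only finitely many cells are involved. If $f_x$ is constant on $P$, or if $P$ misses $f_x^{-1}(I_j)$, the left side of (b) is zero once (a) holds. Otherwise the right side is positive, and the left side is a Riemann sum for an integral which, by the coarea formula, is at most half the right side.

By (a), the set $H_1\cap\dots\cap H_j$ is a union of cells of $K_j$ of dimension at most $m-j$, and those of dimension $m-j$ lie in open $m$-simplices.

\subsection{Minimal cuts}
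A \emph{$j$-labeling} is a function $\ell:X\to Q\sqcup\{*\}$, constant on the cells of $K_j$, such that $\ell^{-1}(*)\subset H_j$ and such that $\ell^{-1}(x)$ is an open subset of $\{f_x<2m\}$ for each $x\in Q$. Each cell has finitely many possible labels. So the tuples $\omega=(\ell_1,\dots,\ell_m)$, where $\ell_j$ is a $j$-labeling, form a compact metrizable $Q$-space $\Omega$. For $\omega\in\Omega$ put
\[
Z_0=X,\qquad Z_j=Z_{j-1}\cap\ell_j^{-1}(*).
\]

\begin{lemma}\label{lem:empty}
There is a $Q$-invariant probability measure on $\Omega$ for which $Z_m$ is almost surely empty.
\end{lemma}
\begin{proof}
Invariant probability measures exist. Give the elements of $Q$ independent uniform priorities in $[0,1]$, and fix $r_j\in T_j$. Let $\ell_j$ be $*$ on $H_j$, and at any other point let it be the element of highest priority among those $x$ with $f_x<r_j$ at that point.

Let $\Delta$ be the union of the open $m$-simplices with $g_0=1$, and put $E_j(\omega)=\vol_{m-j}(Z_j\cap\Delta)$. These functions are continuous. By weak-$*$ compactness, some invariant probability measure $\mu$ minimizes $(\int E_1\,d\mu,\dots,\int E_m\,d\mu)$ lexicographically. We claim that almost surely, for all $j$, all $x\in Q$ and all $r\in T_j$,
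\begin{equation}\label{eq:min}
\vol_{m-j}(Z_j\cap\{f_x\leq r\})\leq\vol_{m-j}(Z_{j-1}\cap\{f_x=r\}).
\end{equation}

Fix $j$ and $r$, and let $\delta(x,\omega)$ be the left side minus the right side. The \emph{move at $x$} changes $\ell_j$ to $x$ on $\{f_x<r\}$ and to $*$ on $\{f_x=r\}$. The result is again a $j$-labeling, and the volume of $Z_j$ in $\{f_x\leq r\}$ drops by $\delta(x,\omega)$. Choose new priorities independently of $\omega$, and let $A$ be the set of those $x$ that have the highest priority in their closed ball of radius $6m$. The sets $\{f_x\leq2m\}$ with $x\in A$ are disjoint. Perform the move at every $x\in A$ with $\delta(x,\omega)>0$.

The resulting measure is invariant, and it has the same integrals of $E_1,\dots,E_{j-1}$. By invariance, the expected drop in $\Delta$ caused by $x$ equals the expected drop in $x^{-1}\Delta$ caused by $1$. Summing over $x$ shows that the integral of $E_j$ drops by
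\[
\mathbb P(1\in A)\int\max\{\delta(1,\omega),0\}\,d\mu .
\]
By minimality this is zero, which proves \eqref{eq:min}.

Now put $v_j=\vol_{m-j}(Z_j\cap\{f_x\leq2m-j\})$. Averaging \eqref{eq:min} over $T_j$ and using (a) and (b) gives $v_j\leq2\sqrt m\,v_{j-1}$. By \eqref{eq:ball} and $4e^2<30$,
\[
v_m\leq\frac{(2\sqrt m\,|S|^4)^m}{m!}\leq\left(\frac{2e|S|^4}{\sqrt m}\right)^m<1 .
\]
But $v_m$ is the number of points of $Z_m\cap\{f_x\leq m\}$. This set is therefore empty for every $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Suppose that $Z_m(\omega)$ is empty. For a cell $P$ of $K_m$, let $j(P)$ be the least $j$ with $\ell_j(P)\neq*$, and put $a(P)=\ell_{j(P)}(P)\in Q$. Let $A_i=\bigwedge^{i+1}\R[Q]$. The alternating bar complex $A_*$ is a projective resolution of $\R$ over $\R Q$.

Barycentric subdivision of $K_m$ defines a chain map $\phi_\omega:C_*(X;\R)\to A_*$. It sends an $i$-simplex to the signed sum of the elements $a(P_0)\wedge\dots\wedge a(P_i)$, taken over the full flags of cells in that simplex. In a flag $P_0<\dots<P_m$, two cells have the same value of $j$. Since the sets $\ell_j^{-1}(x)$ are open, these two cells have the same value of $a$. Thus $\phi_\omega$ is zero in degree $m$.

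On a given simplex, $\phi_\omega$ takes only finitely many values as $\omega$ varies. We may therefore average it against the measure of Lemma \ref{lem:empty}. The average is a $Q$-equivariant, augmentation preserving chain map which is zero in degree $m$. As $C_*(X;\R)$ is free, any two equivariant augmentation preserving chain maps to $A_*$ are equivariantly homotopic. Hence the canonical map $H_m(X/Q;\R)\to H_m(Q;\R)$ is zero.
\end{proof}

\section{Central quotients and higher signatures}
\subsection{Finiteness of the quotient}
A group is of type $FP(\Q)$ if its trivial module $\Q$ has a finite resolution by finitely generated projective modules over the rational group ring.

\begin{lemma}\label{lem:quotient}
Let $\Gamma$ be of type $FP(\Q)$, and let $z\in\mathrm Z(\Gamma)$ have infinite order. Then $Q=\Gamma/\langle z\rangle$ is of type $FP(\Q)$, and $\cd_\Q Q\leq\cd_\Q\Gamma-1$.
\end{lemma}
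\begin{proof}
We begin with Eisenbud's periodicity argument \cite{eisenbud}. Put $\Lambda=\Q\Gamma$ and $\bar\Lambda=\Lambda/(z-1)=\Q Q$. Say that a $\bar\Lambda$-module has \emph{length at most $l$} if it has a resolution of length $l$ by finitely generated projective $\Lambda$-modules. Since $z-1$ is not a zero divisor, $\bar\Lambda$ has length at most $1$. So if $N$ has length at most $l$, the kernel of a surjection $\bar\Lambda^a\to N$ has length at most $\max\{1,l-1\}$.

Consequently some $\bar\Lambda$-syzygy $N$ of $\Q$ has a resolution $0\to P_1\to P_0\to N\to0$ by finitely generated projective $\Lambda$-modules. The snake lemma for multiplication by $z-1$ gives an exact sequence
\[
0\to N\to P_1/(z-1)P_1\to P_0/(z-1)P_0\to N\to0 .
\]
Splicing copies of it, we get an eventually periodic resolution $F_*$ of $\Q$ by finitely generated projective $\bar\Lambda$-modules.

Add projective complements, periodically and with zero differential, to make $F_*$ a direct summand of an augmented complex $F'_*$ of based free modules. Only finitely many matrices occur as differentials of $F'_*$. Let $S=S^{-1}\ni1$ be a finite generating set of $Q$ which contains the supports of their entries.

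Define an equivariant chain map $\psi$ from $F'_*$ to the homogeneous bar resolution as follows. A basis element $b$ of degree $0$ goes to its augmentation times $(1)$. In higher degrees put $\psi(b)=c\,\psi(\partial b)$, where $c(g_0,\dots,g_i)=(1,g_0,\dots,g_i)$. By induction, $\psi(b)$ is a combination of $S$-paths that start at $1$. The restriction of $\psi$ to $F_*$ is a homotopy equivalence, so every class in $H_*(Q;\Q)$ is represented by $S$-paths. By Proposition \ref{prop:sparse}, $H_m(Q;\Q)=0$ for all large $m$.

In particular, the Euler class $e\in H^2(Q;\Q)$ of the extension is nilpotent. For any $\Q Q$-module $V$, the Gysin sequence
\[
H^{j+1}(\Gamma;V)\to H^j(Q;V)\xrightarrow{\ e\ }H^{j+2}(Q;V)
\]
shows that multiplication by $e$ is injective for $j\geq\cd_\Q\Gamma$. Hence $H^j(Q;V)=0$ in this range, and $F_*$ can be truncated to a finite projective resolution.
\end{proof}

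\subsection{Pontryagin numbers}
The Novikov conjecture for a finitely presented group $\Pi$ asserts the homotopy invariance of the higher signatures of manifolds over $B\Pi$. It is equivalent to the injectivity, for all $n$, of the assembly map
\[
\bigoplus_iH_{n-4i}(\Pi;\Q)\to L_n(\Z\Pi)\otimes\Q .
\]
This map sends the image of $L(M)\cap[M]$ to the rational symmetric signature of $M$. Moreover, the map from $L_n(\Z\Pi)$ to the projective symmetric $L$-group of $\Q\Pi$ is a rational isomorphism. For these facts see \cite{ranicki,KL}.

\begin{lemma}\label{lem:novikov}
If the Novikov conjecture holds for groups of type F, then the rational Pontryagin numbers of every oriented centered topological manifold $M$ vanish.
\end{lemma}
\begin{proof}
Let $n=\dim M$, let $z\neq1$ be central in $\Gamma=\pi_1M$, and let $Q$ and $e$ be as above. Then $\cd_\Q Q<n$.

We first show that $Q$ satisfies the Novikov conjecture. Choose $b\in H^2(T^{2n};\Z)$ with $b^n\neq0$. Let $\Pi$ be the central extension of $Q\times\Z^{2n}$ with integral Euler class $e-b$. It has $\Gamma$ as a normal subgroup with quotient $\Z^{2n}$, so it is of type F. For $y\in H^*(Q;\Q)$, the class $y\sum_{j=0}^ne^jb^{n-j}$ is annihilated by $e-b$. It is therefore the fiber integral of some $y'\in H^*(\Pi;\Q)$. Given a closed oriented manifold $N$ over $BQ$, let $N'\to N\times T^{2n}$ be the circle bundle with Euler class $e-b$. Then
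\[
\langle L(N')y',[N']\rangle=\pm\langle b^n,[T^{2n}]\rangle\,\langle L(N)y,[N]\rangle .
\]
The construction $N\mapsto N'$ turns homotopy equivalences over $BQ$ into homotopy equivalences over $B\Pi$. So the conjecture for $\Pi$ implies the conjecture for $Q$.

Next regard $M\to BQ$ as a circle fibration, and write $(BQ,M)$ for the associated pair of disc and circle fibrations. Since $H_n(Q;\Q)=0$, the class $[M]$ lifts to $H_{n+1}(BQ,M;\Q)$. Cap product with this lift maps the cohomology sequence of the pair to its homology sequence, with coefficients in any $\Q Q$-module $V$. Under the Thom isomorphisms, the maps in this ladder are Poincar\'e duality for $M$ and maps
\[
\phi_j:H^j(Q;V)\to H_{n-1-j}(Q;V).
\]
For $j<0$ both groups are zero. If $\phi_{j-2}$ and $\phi_{j-1}$ are isomorphisms, then so is $\phi_j$, by the five lemma. Thus $(BQ,M)$ satisfies Poincar\'e--Lefschetz duality over $\Q Q$.

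By Lemma \ref{lem:quotient}, the chain complexes of this pair are equivalent to finite projective ones. So the pair is an algebraic null-cobordism of the symmetric signature of $M$ over $\Q Q$. By the Novikov conjecture for $Q$, the class $L(M)\cap[M]$ maps to zero in $H_*(Q;\Q)$. The ladder now shows that $L(M)$ is pulled back from $H^*(Q;\Q)$. The same is then true of every polynomial in the rational Pontryagin classes, and $H^n(Q;\Q)=0$.
\end{proof}

\begin{lemma}\label{lem:converse}
If the Novikov conjecture fails for a group $\Pi$ of type F, then some oriented centered topological manifold has a nonzero rational Pontryagin number.
\end{lemma}
\begin{proof}
Let $x\neq0$ lie in the kernel of the assembly map. Replacing $\Pi$ by $\Pi\times\Z^a$ and $x$ by $x\times[T^a]$, we may assume that the degrees of the components of $x$ are positive multiples of $4$. Let $x_{4j}$ be a nonzero component. The Pontryagin character provides an oriented vector bundle $\xi$ over $B\Pi$ with $\langle L_j(\xi),x_{4j}\rangle\neq0$.

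Thicken $B\Pi$ to a compact manifold $N_0$ with stable tangent bundle $\xi$. Davis' reflection trick \cite[Chapter 11]{davis} embeds $N_0$, in codimension zero, as a retract of a closed oriented aspherical manifold $N$. Choose $r>\dim N$ so that $n=\dim N+r$ is divisible by $4$. The image of $x$ in $H_*(N\times T^r;\Q)$ lies in the kernel of assembly, and its Poincar\'e dual $x^*$ lives in degrees at least $r$.

By the topological surgery exact sequence, there is a homotopy equivalence $M\to N\times T^r$ under which $L(M)=L(N)+kx^*$ for some $k\neq0$. The manifold $M$ is centered. Since $L(N)$ lives in degrees below $r$,
\[
\langle L_j(M)L_{n/4-j}(M),[M]\rangle=k\langle L_j(\xi),x_{4j}\rangle\neq0.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}
\subsection{Proof of Theorem \ref{A}}
Let $m-1$ be a positive multiple of $2^n$. For even $d$ with $4\leq d<n$, Lemma \ref{lem:Xd} and Lucas' theorem give $\kappa_{s_m}(X_d)=t^{m-d}$, which has odd degree.

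If $n\geq5$ is odd, apply Lemma \ref{lem:hyp} to $X_{n-1}$ and the classes $s_m$. If $n\geq10$ is even, let $N$ be an oriented $5$-manifold with $s_5[N]=1$, with the trivial action. Then $\kappa_{s_5s_m}(X_{n-6}\times N)=\kappa_{s_m}(X_{n-6})$, and we apply Lemma \ref{lem:hyp} to $X_{n-6}\times N$. This proves (1). Part (2) follows from Proposition \ref{prop:odd} and Lemma \ref{lem:hyp}.\qed

\subsection{Proof of Theorem \ref{B}}
For $n\leq2$ only the zero class has to be represented, and a torus does this. For $n\geq3$ the existence statements follow from Lemmas \ref{lem:ideal} and \ref{lem:hyp}. The unoriented converse is Gottlieb's theorem. The oriented converse follows from Lemma \ref{lem:novikov}, because a class with vanishing Pontryagin numbers is torsion.\qed

\subsection{Proof of Theorem \ref{C}}
We may assume $n\geq1$. The center is torsion-free of rank at most $n$. If $A\subset\mathrm Z(\Gamma)$ is finitely generated, then applying Lemma \ref{lem:quotient} successively to the elements of a basis gives $\cd_\Q(\Gamma/A)\leq n-\rank A$. It remains to show that the center is finitely generated.

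Take such an $A$ of maximal rank and put $Q=\Gamma/A$. The Serre spectral sequence of $B\Gamma\to BQ\to K(A,2)$ shows that $H_*(Q;\Z)$ is finitely generated in each degree. So $H^{2n}(Q;\Z)$ is finite, say of exponent $\nu$.

Let $w\in\mathrm Z(\Gamma)$, and let $d$ be the order of its image in $Q$, which is finite. Over the cyclic group $C_d$ generated by this image, the extension has class $w^d\in A/A^d=H^2(C_d;A)$. This class has order exactly $d$: if $w^{dj}=a^d$ with $a\in A$, then $w^j=a$. Hence some homomorphism $A\to\Z$ carries the extension class to an element $e\in H^2(Q;\Z)$ that restricts to a generator of $H^2(C_d;\Z)$. Then $e^n$ restricts to an element of order $d$, so $d$ divides $\nu$. It follows that $w\mapsto w^\nu$ embeds $\mathrm Z(\Gamma)$ in $A$.\qed

\subsection{Proof of Theorem \ref{D}}
Let $M$ be oriented and centered of dimension $n$, and put $\Gamma=\pi_1M$ and $C=\mathrm Z(\Gamma)$. By Theorem \ref{C}, $C\cong\Z^k$ with $k\geq1$. The fibration underlying the universal block bundle is pulled back from
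\[
\pi:B(\Gamma/C)\to K(C,2).
\]

(1) We have $H^*(K(C,2);R)=R[x_1,\dots,x_k]$. Let $\nu$ be the exponent of the finite group $H^{2n}(\Gamma/C;\Z)$. For every $y\in H^*(\Gamma/C;R)$,
\[
\nu x_1^n\,\pi_!(y)=\pi_!\big(\nu\,\pi^*(x_1^n)\,y\big)=0,
\]
so $\nu\,\pi_!(y)=0$. If $M$ satisfies the identity block Borel conjecture, then every tautological class has the form $\pi_!(y)$. So they all vanish when $R$ is torsion-free.

Conversely, suppose that $R$ has torsion. Then $\F_p$ embeds additively in $R$ for some $p$. The manifolds of Theorem \ref{A} have dimension at least $5$ and $\mathrm{CAT}(0)$ fundamental groups. These groups satisfy the Farrell--Jones conjectures \cite{BL,wegner}, so the manifolds satisfy the identity block Borel conjecture. Their nonzero tautological classes are detected on $BS^1$, and $H^*(BS^1;\F_p)\to H^*(BS^1;R)$ is injective. So the conjecture fails over $R$.

(2) The vanishing conjecture in degree $0$ implies the Novikov conjecture for groups of type F, by Lemma \ref{lem:converse}. Now assume the latter. The fiberwise Euler class is pulled back from $H^n(\Gamma/C;\Q)$, which is zero by Theorem \ref{C}. We therefore only need to consider polynomials $\cc$ in the Pontryagin classes.

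The rational homology of $\BTop(M)$ is spanned by maps from closed connected stably parallelizable manifolds $B$. By hyperbolization we may take $B$ aspherical. The total space $E$ of the induced block bundle is a closed oriented aspherical manifold. Its stable tangent bundle is the stable vertical tangent bundle \cite[Section 2]{HLLRW}, so $\langle\kappa_\cc,[B]\rangle$ is a Pontryagin number of $E$. Since the fiber transport is homotopically trivial, $\pi_1E$ acts on its normal subgroup $\Gamma$ by inner automorphisms. Thus $C$ is central in $\pi_1E$, and the Pontryagin number vanishes by Lemma \ref{lem:novikov}.\qed

\begin{remark}
The proof of Theorem \ref{D}(1) shows that, if $M$ satisfies the identity block Borel conjecture, a single integer $\nu$ annihilates all its tautological classes over all rings. Such an $M$ is therefore a counterexample at only finitely many primes.
\end{remark}

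\begin{remark}
We have not decided whether Theorem \ref{A}(1) holds in dimensions $6$ and $8$, or whether the examples of Theorem \ref{A}(2) can be taken smooth. The unrestricted rational conjecture also remains open: Theorem \ref{D}(2) identifies it with a case of the Novikov conjecture, which we do not prove.
\end{remark}

\end{document}
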